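\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\s}{\mathbf{S}}
\newcommand{\mgl}{\mathrm{MGL}}
\newcommand{\mbp}{\mathrm{MBP}}
\newcommand{\bp}{\mathrm{BP}}
\newcommand{\hz}{\mathrm{H}\mathbb{F}_p}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Gr}{\mathrm{Gr}}
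\newcommand{\st}{\mathbf{Stable}}
\newcommand{\com}{\mathbf{comod}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{\textsc{Isotropic motivic spectra over function fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe the isotropic stable motivic homotopy category over the function field of any complex variety of positive dimension, at every prime $p$. Its cellular part is, with no completion, the stable category of comodules over the dual of the algebra of reduced powers, which for $p=2$ is the classical dual Steenrod algebra. So the answer known over flexible fields already holds over $\C(t)$, a field of cohomological dimension one. The whole category is algebraic, and hom-groups between its compact objects are finite. The main geometric input is a Lefschetz-type theorem for subvarieties of very general zero loci. It implies that over these fields every homologically trivial cycle mod $p$ is anisotropic.
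\end{abstract}

\section{Introduction}

A variety over a field $k$ is anisotropic at a prime $p$ if $p$ divides the degree of each of its closed points. Annihilating these varieties gives Vishik's category of isotropic motives $\DM(k/k)$ \cite{V1} and Tanania's isotropic stable homotopy category $\SH(k/k)$ \cite{T1}, with unit $\X$. The purpose of the construction is to remove the arithmetic of $k$ and to be left with something as simple as topology.

This works when $k$ is flexible, that is, of the form $k_0(t_1,t_2,\dots)$. For such a field and $p=2$, Vishik showed that the isotropic cohomology of a point is an exterior algebra. Tanania \cite{T1,T2}, guided by Gheorghe--Wang--Xu \cite{GWX}, then identified the cellular modules over the $\mathrm{H}\mathbb{F}_2$-completion of $\X$ with the stable category of comodules over the dual Steenrod algebra. In characteristic zero, isotropic and numerical Chow groups agree over flexible fields \cite{V2}, which produces points of Balmer spectra \cite{V2,DV}. For later developments see \cite{DT,Ku}, and \cite{T3} for the real numbers.

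Flexibility is regarded as essential in \cite{T2}, and for a good reason. The computations rest on the anisotropic Pfister quadrics of symbols of unbounded length, so they need infinite cohomological dimension. Over $\C(t)$ nothing of this kind is available: symbols mod $p$ of length two vanish, and all smooth projective rationally connected varieties have rational points \cite{GHS}. Our main result is that the conclusion holds there nevertheless.

Let $\Pa_*=\F[\xi_1,\xi_2,\dots]$ be the dual of the algebra of reduced powers, with $\xi_i$ in weight $p^i-1$. For $p=2$ this is the classical dual Steenrod algebra. By a \emph{complex function field} we mean a finitely generated extension of $\C$ different from $\C$.

\begin{thm}\label{A}
Let $k$ be a complex function field and $p$ a prime. There is an equivalence of stable $\infty$-categories
$$\SH(k/k)_{cell}\simeq\st(\Pa_*).$$
It identifies $\pi_{2b-s,b}(\X)$ with $\Ext^{s,b}_{\Pa_*}(\F,\F)$. For $p=2$, the isotropic stable stems over $\C(t)$ thus form the $E_2$-page of the classical Adams spectral sequence.
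\end{thm}

No completion appears here, and the method is not limited to cellular objects. Write $\Ch^{iso}_*$ for Chow groups mod $p$, modulo the classes coming from anisotropic varieties.

\begin{thm}\label{B}
Let $k$ be a complex function field and $p$ a prime. Then $\SH(k/k)\simeq\Ind\D^b(\T)$ for an ordinary exact category $\T$. For every smooth projective variety $X$,
$$\pi_{2b-s,b}(\X\wedge X_+)\cong\Ext^{s,b}_{\Pa_*}(\F,\Ch^{iso}_*(X)).$$
All hom-groups between compact objects of $\SH(k/k)$, and of $\DM(k/k)$, are finite.
\end{thm}

These theorems need a new supply of anisotropic varieties. Let $I(p)$ be the ideal of those classes in the Lazard ring $\Laz$ whose Chern numbers are all divisible by $p$. Chern numbers are degrees of zero-cycles, so anisotropic varieties have their classes in $I(p)$.

\begin{thm}\label{C}
Let $k$ be a complex function field and $p$ a prime.
\begin{enumerate}
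\item The classes of anisotropic smooth projective $k$-varieties generate $I(p)$.
\item If $X$ is smooth and projective over $k$, every cycle mod $p$ on $X$ which is homologically trivial on $X_{\bar k}$ vanishes in $\Ch^{iso}_*(X)$.
\end{enumerate}
\end{thm}

This is a global phenomenon. Over $\C((t))$ the index of a proper variety divides $\chi(\OO)$ \cite{ELW}, so there even the class $v_1\in I(p)$ is missed. Ottem and Suzuki \cite{OS} showed that this divisibility can fail for Enriques surfaces over $\C(t)$. Theorem \ref{C} says that over $\C(t)$ only the obvious restrictions from cobordism remain.

We deduce Theorem \ref{C} from a statement in complex geometry, Theorem \ref{lef}. Let $E$ be a globally generated vector bundle on a projective variety $Z$, and let $Y$ be the zero locus of a very general section of a suitable high twist of $E$. Then the class in $H_*(Z,\F)$ of any subvariety of $Y$ of positive dimension is divisible by the top Chern class of $E$. For hypersurfaces in projective space this is a mod $p$ form, in large degree, of a conjecture of Griffiths and Harris \cite{GH}. The specialization method of Koll\'ar \cite{Ko} and Paulsen \cite{Pa} loses a factorial of the dimension. We cannot afford that loss, because $v_m$ has dimension $p^m-1$.

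Like these authors, we degenerate $Y$. We let it break into one component and $p^\rho$ further divisors, permuted by $(\Z/p)^\rho$, and apply the Euler class argument of Smith theory. The difficulty is that the subvariety only spreads out over an unknown cover of the parameter space. We control this cover by a depth estimate for perverse sheaves. That step was suggested by the connectedness theorems of \cite{FL} and by Bhatt's work on absolute integral closures \cite{Bh}. Degenerations with many parameters are used in a different way in \cite{EGS}.

The second ingredient is the vanishing of isotropic homotopy groups in positive Chow--Novikov degrees. A class in such a degree is represented by a unimodular row, and we show that unimodular rows become trivial once anisotropic divisors are removed. The passage to algebra then follows the pattern of \cite{GWX,T2,BKWX}.

Theorem \ref{C} places isotropic equivalence between homological and numerical equivalence mod $p$. We do not prove that it equals numerical equivalence over function fields.\\

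\textbf{Outline.} Sections 2 and 3 fix the notation and collect basic facts on the isotropic sphere. Section 4 proves the theorem on zero loci, and Section 5 derives Theorem \ref{C} from it. Section 6, which is independent of these two, establishes the vanishing in positive Chow--Novikov degrees. In Section 7 we compute isotropic Brown--Peterson homology and homotopy groups. Sections 8 and 9 complete the proofs of Theorems \ref{A} and \ref{B}.

\section{Notation}

The following notation is used throughout.\\

\begin{tabular}{c|l}
$p$ & a prime\\
$k=\C(B)$ & $B$ a smooth projective complex variety of dimension $d\ge1$\\
$\SH(k)$, $\s$ & stable motivic homotopy category and its unit\\
$\Th_X(\xi)$ & Thom spectrum of a virtual vector bundle $\xi$ on $X$\\
$\mgl$, $\mbp$ & algebraic cobordism and Brown--Peterson spectra\\
$\Omega_*$, $\Laz$ & Levine--Morel algebraic cobordism and the Lazard ring\\
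$\Ch_*$ & Chow groups mod $p$\\
$H^*$ & singular cohomology with $\F$-coefficients\\
$\Pa_*$ & $\bp_*\bp/(p,v_1,v_2,\dots)$, graded by weight\\
$\com(\Pa_*)$ & finite-dimensional graded $\Pa_*$-comodules\\
$\st(\Pa_*)$ & $\Ind\D^b(\com(\Pa_*))$, the stable category of \cite{Ho}
\end{tabular}\\[1em]

We write $[-,-]$ for hom-groups in $\SH(k)$ and $\Sigma$ for $\Sigma^{1,0}$. The Chow--Novikov degree of $\pi_{a,b}$ is $a-2b$. Smooth $k$-varieties need not be connected. For a $k$-variety $X$ we define $H^*(X_{\bar k})$ by means of an abstract isomorphism $\bar k\cong\C$; it agrees with \'etale cohomology.

\section{The isotropic sphere spectrum}

We recall the construction of \cite[Section 2]{T1}, which makes sense at every prime, and bring it into a geometric form.

A $k$-scheme of finite type is \emph{anisotropic} if all its closed points have degree divisible by $p$. A scheme mapping to an anisotropic scheme is anisotropic, and so is a finite union of anisotropic subschemes. An open subset is called \emph{large} if its complement is anisotropic.

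\begin{dfn}
Let $\mathbf{Q}$ be the disjoint union of all connected anisotropic varieties and $\check C(\mathbf{Q})$ its \v{C}ech simplicial scheme. The isotropic sphere $\X$ is the cofibre of $\Sigma^\infty_+\check C(\mathbf{Q})\to\s$. It is an idempotent algebra. The category $\SH(k/k)$ is that of $\X$-modules, and $\SH(k/k)_{cell}$ is the localising subcategory generated by the objects $\X(b)=\Sigma^{2b,b}\X$.
\end{dfn}

The object $\check C(\mathbf{Q})$ only depends on which connected smooth schemes map to $\mathbf{Q}$. A smooth compactification of a smooth anisotropic variety is anisotropic \cite[Proposition 6.8]{GLL}. So we may and do assume that the components of $\mathbf{Q}$ are smooth and projective.

\begin{lem}\label{large}
If $U$ is a large open subset of a smooth variety $X$, then $\X\wedge U_+\to\X\wedge X_+$ is an equivalence.
\end{lem}
\begin{proof}
Stratify $X\setminus U$ by smooth varieties with trivial normal bundles. By purity, $X/U$ is an iterated extension of suspensions of the strata, and $\X$ annihilates them.
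\end{proof}

\begin{lem}\label{approx}
Every map from a compact motivic spectrum to $\X$ factors through $(P/Q')^{\wedge n}$, for some $n$, some projective space $P$ and some smooth closed anisotropic subvariety $Q'\subset P$.
\end{lem}
\begin{proof}
For $Q$ smooth, projective and anisotropic, let $C_Q$ be the cofibre of $Q_+\to\s$. The space $\check C(Q)$ is the infinite join of $Q$, so $\X$ is the filtered colimit of the $C_Q^{\wedge n}$. It suffices to show that $C_Q$ is a retract of some $P/Q'$.

We use Jouanolou's device. Embed $Q$ in $\PP^m$. Let $P$ be the projective space of square matrices of size $m+1$, and let $Q'=Q\times(\PP^m)^\vee\subset P$ be the Segre embedding. The locus $P^\circ$ of nonzero trace is an affine space, and $Q'\cap P^\circ\to Q$ is an affine bundle. Hence the composite of the maps of pairs
$$(P^\circ,Q'\cap P^\circ)\to(P,Q')\to(\Spec k,Q)$$
induces an equivalence on cofibres.
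\end{proof}

\section{Subvarieties of very general zero loci}

In this section all varieties are complex, and sheaves are sheaves of $\F$-vector spaces for the classical topology. Our aim is the following result.

\begin{thm}\label{lef}
Let $Z$ be a projective variety of dimension $n\ge1$, let $E$ be a globally generated vector bundle of rank $r$ on $Z$, and let $A$ be a very ample line bundle. Choose a power $q>1$ of $p$ with $q\ge n$. Put $N=\max(n,h^0(E))$ and let $a\ge 2N+2q^2$.

Let $Y$ be the zero locus of a very general section of $E\otimes A^{qa}$. If $C\subset Y$ is a closed subvariety of dimension $j\ge1$, and $y\in H^{2j}(Z)$ satisfies $y\cdot c_r(E)=0$, then $\langle y,[C]\rangle=0$.
\end{thm}

We first set up the degeneration. Let $G$ be the elementary abelian $p$-group of order $q$. Let $V$ be a vector space of dimension $N$ with a surjection onto $H^0(E)$, and put
$$W=\prod_{\gamma\in G}H^0(A^a),\qquad T=(V\setminus0)\times W,\qquad S=H^0(E\otimes A^{qa}).$$
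The group $G$ acts on $T$ by translating the indices in $W$. The morphism
$$\nu:T\to S,\qquad (s,(g_\gamma))\mapsto s\cdot\prod_{\gamma\in G}g_\gamma$$
is $G$-invariant. Let $T^\circ\subset T$ be the $G$-stable open subset where the $g_\gamma$ have only finitely many common zeros on $Z$.

Let $x$ generate $H^{2N-1}(V\setminus0)$. Let $e\in H^{2(q-1)}(BG)$ be the product of the first Chern classes of all nontrivial characters of $G$. The class $e$ is not nilpotent, and it restricts to zero on every proper subgroup. We consider the equivariant class
$$\theta=x\,e^{q-1}\in H^m_G(T),\qquad m=2N-1+2(q-1)^2\le a.$$

\begin{lem}\label{codim}
The complement of $T^\circ$ has codimension at least $a+1$ in $T$.
\end{lem}
\begin{proof}
Number the sections $g_1,\dots,g_q$. Since $q\ge n$, their common zero locus is finite unless some $g_{i+1}$ vanishes on a positive-dimensional component of $\{g_1=\dots=g_i=0\}$. Any $a+1$ points impose independent conditions on $H^0(A^a)$. So, for fixed $g_1,\dots,g_i$, such $g_{i+1}$ lie in finitely many subspaces of codimension at least $a+1$.
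\end{proof}

The next lemma says that no cover of $S$ can kill $\theta$.

\begin{lem}\label{survive}
Let $f:S'\to S$ be a proper surjective morphism, and let $T'=T^\circ\times_SS'$, with $G$ acting on the first factor. Then $\theta$ is nonzero in $H^m_G(T')$.
\end{lem}
\begin{proof}
Choose a nonempty locally closed subvariety $U\subset S'$ such that the induced map $u:U\to S$ is \'etale, and put $\mathcal K=Ru_*\F$. The unit $\F\to\mathcal K$ factors through $Rf_*\F$. By proper base change, it suffices to show that $\theta$ is nonzero in $H^m_G(T^\circ,\nu^*\mathcal K)$.

We first show that it is nonzero in $H^m_G(T,\nu^*\mathcal K)$. The $G$-fixed subspace $(V\setminus0)\times\{0\}$ is mapped by $\nu$ to $0\in S$. Restriction to it sends $\theta$ to
$$x\otimes e^{q-1}\otimes1\in H^*(V\setminus0)\otimes H^*(BG)\otimes H^*(\mathcal K_0).$$
The image of $u$ is dense, so $1\in H^0(\mathcal K_0)$ is nonzero, and so is this tensor.

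Next we bound the depth of $\nu^*\mathcal K$. Put $l=\dim S$. Since $u$ is quasi-finite, $\mathcal K[l]$ lies in ${}^{\mathrm p}D^{\ge0}(S)$ for the middle perversity \cite[2.2.5]{BBD}. As $T$ is smooth, the pullback of $\mathcal K[l+\dim T]$ to $T\times S$ lies in ${}^{\mathrm p}D^{\ge0}$. Restriction to a principal divisor takes ${}^{\mathrm p}D^{\ge i}$ to ${}^{\mathrm p}D^{\ge i-1}$ \cite[4.1.10]{BBD}. The graph of $\nu$ is cut out by $l$ equations. Therefore
$$\nu^*\mathcal K[\dim T]\in{}^{\mathrm p}D^{\ge0}(T).$$
Let $\iota$ be the inclusion of $T\setminus T^\circ$. The functor $\iota^!$ preserves ${}^{\mathrm p}D^{\ge0}$. On a variety of dimension $\delta$, objects of ${}^{\mathrm p}D^{\ge0}$ have no cohomology sheaves in degrees below $-\delta$. By Lemma \ref{codim}, the complex $\iota^!\nu^*\mathcal K$ is thus concentrated in degrees $\ge a+1>m$. The same then holds for the equivariant cohomology of $\nu^*\mathcal K$ with supports in $T\setminus T^\circ$. So $H^m_G(T,\nu^*\mathcal K)\to H^m_G(T^\circ,\nu^*\mathcal K)$ is injective.
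\end{proof}

\begin{lem}\label{thom}
Let $K=\{(z,s)\in Z\times V: s(z)=0\}$ and let $K^\times$ be the subset where $s\neq0$. For $y$ as in Theorem \ref{lef}, the class $xy$ vanishes in $H^*(K^\times)$.
\end{lem}
\begin{proof}
The variety $K$ is a subbundle of $Z\times V$ with quotient $E$. The Thom class of $V$ restricts to $c_r(E)$ times the Thom class of $K$. Hence the coboundary of $xy$ in $H^*(K,K^\times)$ is zero, and $xy$ comes from $H^{2N-1+2j}(K)=H^{2N-1+2j}(Z)$. This group vanishes because $N\ge n$ and $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lef}]
The relative Hilbert scheme of the universal zero locus over $S$ has countably many irreducible components, each projective over $S$. A very general section avoids the images of those which do not map onto $S$. So there are an irreducible variety $S'$, proper and surjective over $S$, and a flat family $\mathcal C\subset Z\times S'$ of $j$-dimensional subschemes of the corresponding zero loci, with $C$ among its fibres.

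A proper flat family $\pi$ with fibres of dimension $j$ has a trace map $\Tr:R^{2j}\pi_*\F\to\F$. It commutes with base change and is given on stalks by the fundamental cycles of the fibres \cite[XVIII, 2.9]{SGA}. Thus $\Tr(y)$ is the constant function $\lambda=\langle y,[C]\rangle$ on $S'$.

Let $\pi:\mathcal C'\to T'$ be the pullback of the family to $T'=T^\circ\times_SS'$. It is $G$-equivariant. Put $\mathcal R=R^{2j}\pi_*\F$, and let $\bar y\in H^0_G(T',\mathcal R)$ be the image of $y$. Then $\Tr(\theta\bar y)=\lambda\theta$. By Lemma \ref{survive}, it is enough to prove that
$$\theta\bar y=0\quad\text{in } H^m_G(T',\mathcal R).$$

For a locally closed subset $\mathcal D\subset\mathcal C'$, write $\mathcal R(\mathcal D)=R^{2j}(\pi|_{\mathcal D})_!\F$. A stalk of this sheaf is the space of functions on the set of $j$-dimensional irreducible components of a fibre of $\mathcal D$. Hence a decomposition of $\mathcal D$ into an open subset and its complement gives a short exact sequence of sheaves.

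Let $\mathcal D_0\subset\mathcal C'$ be the closed subset where $s(z)=0$. It has a $G$-invariant map to $K^\times$, so $xy=0$ in $H^*_G(\mathcal D_0)$ by Lemma \ref{thom}. Consequently $x\bar y$ maps to zero in $H^*_G(T',\mathcal R(\mathcal D_0))$, and so it comes from $H^*_G(T',\mathcal R(\mathcal C'\setminus\mathcal D_0))$. We show that $e^{q-1}$ annihilates this last group.

At a point of $\mathcal C'\setminus\mathcal D_0$ the set $I=\{\gamma\in G:g_\gamma(z)=0\}$ is nonempty. Let $\mathcal D_i$ be the locus where it has exactly $i$ elements. The equivariant sheaf $\mathcal R(\mathcal C'\setminus\mathcal D_0)$ has a filtration with quotients $\mathcal R(\mathcal D_1),\dots,\mathcal R(\mathcal D_q)$. By the definition of $T^\circ$, the fibres of $\mathcal D_q$ are finite. Since $j\ge1$, we get $\mathcal R(\mathcal D_q)=0$.

For $0<i<q$, the locus $\mathcal D_i$ is the disjoint union of open and closed pieces $\mathcal D_I$ with $|I|=i$, which $G$ permutes. So $H^*_G(T',\mathcal R(\mathcal D_i))$ is a sum of groups $H^*_{G_I}(T',\mathcal R(\mathcal D_I))$, where $G_I$ is the stabiliser of $I$. As $I$ is a nonempty proper subset of $G$, the subgroup $G_I$ is proper, and $e$ acts as zero. There are $q-1$ such layers, which proves the claim.
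\end{proof}

\begin{rem}
Take $Z=\PP^n$, $A=\OO(1)$ and $E=\OO(\delta_0)$, with $0\le\delta_0<q$ divisible by $p$. We find that, for every sufficiently large multiple $\delta$ of $p$, all positive-dimensional subvarieties of a very general hypersurface of degree $\delta$ in $\PP^n$ have degree divisible by $p$. The case needed below is that in which $p$ is small compared with $n$ and $p^2\nmid\delta$.
\end{rem}

\section{Anisotropic cycles over function fields}

We return to the field $k=\C(B)$ and prove Theorem \ref{C}. The following proposition takes over the role played by generic equations over a flexible field.

\begin{prop}\label{zero}
Let $X$ be a connected smooth projective $k$-variety, and let $E$ be a globally generated vector bundle of rank $r\ge1$ on $X$ with $c_r(E)=0$ in $H^{2r}(X_{\bar k})$. Then, for some line bundle $A'$ on $X$, the bundle $E\otimes (A')^{p^2}$ has a section whose zero locus is anisotropic, and is smooth of codimension $r$ or empty.
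\end{prop}
\begin{proof}
The bundle $E$ defines a map from $X$ to a Grassmannian. Let $Z$ be the closure of $X$ in $\PP^n\times\Gr\times B$, for some embedding $X\subset\PP^n_k$. Then $Z\to B$ has generic fibre $X$, and $E$ extends to a globally generated bundle on $Z$.

Let $y\in H^{2d}(Z)$ be the pullback of the class of a general point $b\in B$. By smooth and proper base change, $c_r(E)$ vanishes on the fibre $Z_b$, hence on a neighbourhood of it. Since $y$ is supported on $Z_b$, we have $y\cdot c_r(E)=0$.

Apply Theorem \ref{lef} with $a$ divisible by $p$. By Bertini's theorem on the smooth locus of $Z$, the generic fibre $Y_k$ of $Y\to B$ is smooth of codimension $r$ in $X$, or empty. The closure of a closed point of $Y_k$ is a subvariety $C\subset Y$ of dimension $d\ge1$. The degree of the point is congruent to $\langle y,[C]\rangle=0$ modulo $p$.
\end{proof}

\begin{cor}\label{vn}
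The classes of anisotropic smooth projective $k$-varieties generate the ideal $I(p)\subset\Laz$.
\end{cor}
\begin{proof}
Recall that $I(p)$ is generated by $p$ together with any classes in $I(p)$ of dimensions $p^m-1$, $m\ge1$, whose additive Chern numbers $s_{p^m-1}$ are not divisible by $p^2$ \cite[Section 4.4]{LM}.

An extension of $k$ of degree $p$ gives the class $p$. For $n=p^m$, apply Proposition \ref{zero} to $\OO(p)$ on $\PP^n_k$. We get a smooth anisotropic hypersurface of degree $\delta\equiv p\pmod{p^2}$. Its number $s_{n-1}$ equals $\delta(n+1-\delta^{n-1})$, which is not divisible by $p^2$.
\end{proof}

For a smooth projective variety $X$, let $\Ch^{iso}_*(X)$ be the quotient of $\Ch_*(X)$ by the push-forwards from anisotropic projective varieties \cite{V1}. The idea of reducing a cycle to a complete intersection on a blow-up, used in the next proof, is Vishik's \cite{V1,V2}.

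\begin{thm}\label{hom}
Let $X$ be a smooth projective $k$-variety. If $\alpha\in\Ch_i(X)$ has trivial class in $H^*(X_{\bar k})$, then $\alpha=0$ in $\Ch^{iso}_i(X)$. In particular, $\Ch^{iso}_*(X)$ is finite.
\end{thm}
\begin{proof}
We may assume that $X$ is connected. Lift $\alpha$ to $\Omega_i(X)_{(p)}$ and apply Quillen's idempotent. This gives another lift $u$ of $\alpha$, whose image in $\mathrm{MU}^*(X_{\bar k})_{(p)}$ lies in the summand $\bp^*(X_{\bar k})$. The cohomology $H^*(\bp)$ is generated by the Thom class as a module over the Steenrod algebra. So every characteristic class of $u$ in $H^*(X_{\bar k})$ is a Steenrod operation applied to the class of $\alpha$, and is zero.

Modulo $p$, the class $u$ is represented by a morphism $f:Y\to X$, with $Y$ smooth and projective of pure dimension $i$. Thus $f_*[Y]=\alpha$, and every polynomial in the Chern classes of $T_Y-f^*T_X$ has trivial push-forward in $H^*(X_{\bar k})$.

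On a projective variety, every class in $K_0$ is the difference of a vector bundle and a trivial bundle. Twisting a bundle by the $p$-th power of a line bundle does not change its Chern classes mod $p$. So there is a closed embedding of $Y$ in a Grassmannian $\Gr$, with universal quotient bundle $\mathcal U$, such that
$$c(\mathcal U|_Y)=c(T_Y-f^*T_X)\quad\text{in }\Ch_*(Y).$$
Choose a bundle $\mathcal V$ on $\Gr$ whose class is $\mathcal U-T_{\Gr}$ up to a trivial summand. Let $P=\PP(\mathcal V\oplus\OO)$ be its projective completion. Embed $Y$ in $X\times P$ through the zero section, and let $r\ge1$ be the codimension. Up to a trivial summand, the normal bundle has class $f^*T_X-T_Y+\mathcal U$. Its Chern classes of positive degree therefore vanish mod $p$.

Every class in $H^*(P_{\bar k})$ restricts on $Y$ to a polynomial in the Chern classes of $\mathcal U$. By the K\"unneth formula and Poincar\'e duality for $P$, the class $[Y]$ vanishes in $H^*((X\times P)_{\bar k})$.

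Let $\pi:X'\to X\times P$ be the blow-up of $Y$, with exceptional divisor $D$. The key formula \cite[Proposition 6.7]{Fu} gives $\pi^*[Y]=(-1)^{r-1}D^r$ in $\Ch_*(X')$. So $D^r$ is homologically trivial, and its push-forward to $X$ is $\pm\alpha$. Apply Proposition \ref{zero} to $(\OO(D)\otimes A^p)^{\oplus r}$, with $A$ sufficiently ample. The resulting anisotropic zero locus has class $D^r$ mod $p$.
\end{proof}

\section{Vanishing in positive Chow--Novikov degrees}

The goal of this section is Theorem \ref{vanish}. We begin with two elementary properties of anisotropic hypersurfaces.

\begin{lem}\label{norm}
Every anisotropic closed subset $Q\subset\PP^n_k$, possibly empty, lies in an anisotropic hypersurface.
\end{lem}
\begin{proof}
We use a norm form. Let $Q$ be cut out by forms $f_1,\dots,f_s$ of the same positive degree. Choose a field extension $k'/k$ whose degree is a power of $p$ and is at least $s$, and elements $\omega_1,\dots,\omega_s\in k'$ linearly independent over $k$. The form $\Phi=N_{k'/k}(\sum f_i\omega_i)$ vanishes on $Q$. If $z$ is a closed point of degree prime to $p$, then $k(z)\otimes_kk'$ is a field. So $\Phi(z)=0$ would force $z\in Q$, which is impossible.
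\end{proof}

\begin{lem}\label{pencil}
Let $N$ be a projective $k$-scheme, and let $\Phi,\Psi$ be sections of a line bundle on $N$. If $\{\Phi=0\}$ is anisotropic, then so is $\{\Psi+c\Phi=0\}$ for all but countably many $c\in\C$.
\end{lem}
\begin{proof}
Choose a countable algebraically closed field $F\subset\C$ such that $B$ comes from an $F$-variety $B_0$, and $N,\Phi,\Psi$ are defined over $k_0=F(B_0)$. Let $c\notin F$. The homomorphism $F[c^{-1}]\to F$ killing $c^{-1}$ extends to a place of $\C$ with residue field $F$. Its Gauss extension is a valuation of $k$ which is trivial on $k_0$ and has residue field $k_0$.

Suppose that $\Phi+c^{-1}\Psi$ has a zero over an extension $k'/k$ of degree prime to $p$. The residue characteristic is zero, so $[k':k]=\sum e_if_i$, the sum running over the extensions of the valuation. Some residue degree $f_i$ is then prime to $p$. By properness, the zero specialises to a zero of $\Phi$ over an extension of $k_0$ of degree $f_i$. This contradicts the hypothesis.
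\end{proof}

The next lemma is the stable range argument for rings with many units; compare \cite{GM}.

\begin{lem}\label{row}
Let $U$ be a large open subset of a projective $k$-scheme $N$, and let $f:U\to\A^r\setminus0$ be a morphism, with $r\ge2$. On a smaller large open subset, $f$ is joined to the constant map $(1,0,\dots,0)$ by a chain of naive $\A^1$-homotopies.
\end{lem}
\begin{proof}
By Lemma \ref{norm}, we may assume that $U=\{\Phi\ne0\}$ is affine. Every function $g$ on $U$ has the form $\Psi/\Phi^m$. So, by Lemma \ref{pencil}, $g+c$ is invertible on a large open subset for all but countably many $c\in\C$.

Write $\sum a_if_i=1$. Choose $c\ne0$ such that $a_1+c$ and $f_1+c^{-1}$ are both invertible on a large open subset. There the function
$$f_1+\sum_{i\ge2}\frac{a_i}{a_1+c}\,f_i=\frac{1+cf_1}{a_1+c}$$
is a unit. Hence elementary operations take the row $f$ to $(1,0,\dots,0)$, and each of them gives an $\A^1$-homotopy.
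\end{proof}

We now pass from morphisms to motivic homotopy classes. By \cite[Corollary 4.2.6]{AHW}, the scheme $\A^r\setminus0$ is $\A^1$-naive. This means that, for a smooth affine $k$-scheme $V$, the simplicial set $\Hom(V\times\Delta^\bullet_k,\A^r\setminus0)$ computes the motivic mapping space from $V$ to $\A^r\setminus0$.

\begin{prop}\label{unstable}
Let $Y$ be a smooth projective $k$-variety, $D\subset Y$ a smooth closed subvariety, $V\subset Y$ a large open subset and $D^\circ=D\cap V$. Let $c\ge1$ and $r\ge2$. Every map of pointed motivic spaces
$$\beta:S^{c-1}\wedge(V/D^\circ)\to\A^r\setminus0$$
satisfies $\X\wedge\Sigma^\infty\beta=0$.
\end{prop}
\begin{proof}
By Lemmas \ref{large} and \ref{norm} we may assume that $V$ is affine.

\emph{Step 1: removing the base point.} Let $L$ be the $c$-simplex and $K$ its boundary, and consider the simplicial presheaf
$$h=(V\times K)\cup_{D^\circ\times K}(D^\circ\times L).$$
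A vertex of $K$ gives a section of the projection $h\to V$, with cofibre $S^{c-1}\wedge(V/D^\circ)$. So $\Sigma^\infty_+h\to\Sigma^\infty S^{c-1}\wedge(V/D^\circ)$ is a split epimorphism. It suffices to find a map $h'\to h$ with two properties: it becomes a split epimorphism after applying $\X\wedge\Sigma^\infty_+$, and the composite $h'\to\A^r\setminus0$ is homotopic to the constant map at the base point $(1,0,\dots,0)$.

\emph{Step 2: representing the map by polynomials.} By $\A^1$-naivety and simplicial approximation, after subdividing the pair $(L,K)$ the map $h\to\A^r\setminus0$ is represented by compatible simplicial maps
$$K\to\Hom(V\times\Delta_k^\bullet,\A^r\setminus0),\qquad L\to\Hom(D^\circ\times\Delta_k^\bullet,\A^r\setminus0).$$
View $L$ as a subcomplex of an $M$-simplex. Each simplex $\sigma$ of $L$ determines a face $\Delta_k^\sigma\subset\Delta^M_k$ and a coordinate subspace $\PP^\sigma\subset\PP^M$.

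Let $I$ be the poset of pairs $i=(Y_i,\sigma_i)$, where either $Y_i=Y$ and $\sigma_i\in K$, or $Y_i=D$ and $\sigma_i\in L$, ordered by inclusion. Put $Y_i^\circ=Y_i\cap V$. Then
$$h\simeq\hocolim_{i\in I}\,Y_i^\circ\times\Delta_k^{\sigma_i},$$
and our map is induced by compatible morphisms $f_i:Y_i^\circ\times\Delta_k^{\sigma_i}\to\A^r\setminus0$.

The $f_i$ are restrictions of a single morphism $f:V\times\Delta^M_k\to\A^r$. Indeed, write them as forms of one degree in the barycentric coordinates. Each monomial supported on a simplex of $L$ then has a well-defined coefficient, in $\OO(V)^r$ or in $\OO(D^\circ)^r$. Coefficients of the second kind lift to $\OO(V)^r$.

\emph{Step 3: projective simplices.} By Lemma \ref{norm} there is a form $\Phi=\sum_{l=0}^Mx_l\Phi_l$ on $\PP^M$ with anisotropic zero locus. The morphism
$$\tau=(x_l\Phi_l/\Phi)_l:\{\Phi\ne0\}\to\Delta^M_k$$
takes points of $\PP^\sigma$ to $\Delta^\sigma_k$. Let $N\subset Y\times\PP^M$ be the union of the $Y_i\times\PP^{\sigma_i}$. Then $f\circ(\mathrm{id}\times\tau)$ is a morphism from a large open subset $U\subset N$ to $\A^r\setminus0$. By Lemma \ref{row}, after shrinking $U$ it is naively homotopic to the base point. Put
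$$U_i=U\cap(Y_i\times\PP^{\sigma_i}),\qquad h'=\hocolim_{i\in I}U_i.$$
The maps $\mathrm{id}\times\tau$ define $h'\to h$. The homotopies on $U$ restrict compatibly to the $U_i$, so $h'\to\A^r\setminus0$ is homotopic to the constant map.

By Lemma \ref{large}, the functor $\X\wedge\Sigma^\infty_+$ inverts $U_i\to Y_i\times\PP^{\sigma_i}$ and $Y_i^\circ\times\Delta^{\sigma_i}_k\to Y_i$. It therefore identifies $h'\to h$ with the projection
$$\hocolim_{i\in I}\,Y_i\times\PP^{\sigma_i}\to\hocolim_{i\in I}\,Y_i.$$
This projection has a section, given by the open embeddings $\Delta^{\sigma}_k=\{\sum x_l\neq0\}\subset\PP^{\sigma}$.
\end{proof}

\begin{thm}\label{vanish}
Let $X$ be a smooth projective $k$-variety and $\xi$ a virtual vector bundle on $X$. Then $[\Sigma^c\Th_X(\xi),\X]=0$ for all $c\ge1$.
\end{thm}
\begin{proof}
By Lemma \ref{approx}, a map $\Sigma^c\Th_X(\xi)\to\X$ factors through a map $\alpha$ to some $(P/Q')^{\wedge n}$. It suffices to show that $\X\wedge\alpha=0$. By Atiyah duality and purity, $P/Q'$ is dualisable with dual $\Th_{P\setminus Q'}(-T_P)$. So $\alpha$ is adjoint to a map
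$$\alpha':\Sigma^c\Th_{V'}(\xi')\to\s,$$
where $V'=X\times(P\setminus Q')^n$ is large in $X\times P^n$, and $\xi'$ is a virtual bundle on $X\times P^n$. It is enough to prove that $\X\wedge\alpha'=0$.

Write $\xi'=E-\OO^r$, with $E$ a vector bundle. Since $\A^r\setminus0\simeq S^{2r-1,r}$, we can view $\alpha'$ as a stable map $\Sigma^{c-1}\Th_{V'}(E)\to\A^r\setminus0$. Its source is the suspension spectrum of a space of finite type. By \cite[Theorem 5.2]{Vo}, it comes from a map of pointed motivic spaces, once we add a trivial summand to $E$ and increase $r$ accordingly. The Thom space of $E|_{V'}$ is $\PP(E\oplus\OO)|_{V'}/\PP(E)|_{V'}$. Now Proposition \ref{unstable} applies, with $Y=\PP(E\oplus\OO)$ and $D=\PP(E)$.
\end{proof}

\section{Isotropic Brown--Peterson homology}

We combine the results of Sections 5 and 6 to compute homotopy groups.

\begin{dfn}
Let $\T\subset\SH(k/k)$ be the smallest full subcategory which is closed under extensions and contains $0$ and all $\X\wedge\Th_X(\xi)$, for $X$ smooth and projective. Define $\T_{cell}\subset\T$ in the same way, starting from the objects $\X(b)$.
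\end{dfn}

Both subcategories are closed under smash products and $\X$-linear duals. Their objects are compact in $\SH(k/k)$. They generate $\SH(k/k)$ and $\SH(k/k)_{cell}$ respectively; for the former see \cite{Ri}. By duality, Theorem \ref{vanish} says that
\begin{equation}\label{pos}
\pi_{a,b}(M)=0\qquad\text{for } M\in\T\text{ and } a>2b.
\end{equation}

The spectrum $\mgl$ is the colimit of the Thom spectra $\mgl_n$ of the rank zero tautological classes on the Grassmannians $\Gr(n,2n)$. By the Schubert decomposition, the cofibre of the unit $\s\to\mgl_n$ is an iterated extension of spheres $\Sigma^{2b,b}\s$. So \eqref{pos} remains true after smashing $M$ with copies of $\mgl$ or of $\mgl/\s$.

\begin{lem}\label{mgl}
For $M\in\T$, the groups $\mgl_{a,b}(M)$ vanish unless $a=2b$. For $X$ smooth and projective, $\mgl_{2*,*}(\X\wedge X_+)$ is the quotient of $\Omega_*(X)$ by the classes $[Y\to X]$ with $Y$ anisotropic.
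\end{lem}
\begin{proof}
The case $a>2b$ has just been dealt with. By the Thom isomorphism, it remains to consider $M=\X\wedge X_+$. For any smooth projective $X'$, we have $\mgl_{a,b}(X')=0$ if $a<2b$, and $\mgl_{2b,b}(X')=\Omega_b(X')$ \cite{H,Le}. Now use the skeletal filtration of $\check C(\mathbf{Q})$. It shows that $\mgl_{a,b}(\check C(\mathbf{Q})\times X)$ vanishes for $a<2b$ and is a quotient of $\Omega_b(\mathbf{Q}\times X)$ for $a=2b$. Both claims follow from the cofibre sequence defining $\X$.
\end{proof}

In particular, $\mgl_{**}(\X)=\Laz/I(p)$ by Corollary \ref{vn}. Since $\pi_{1,0}(\X\wedge\mgl/\s)=0$, the ring $\pi_{0,0}(\X)$ embeds in $\mgl_{0,0}(\X)=\F$. So $\X$ is $p$-local.

We use the following facts from \cite{Ve,NSO}. The ring spectrum $\mbp$ is a unital retract of $\mgl_{(2)}$. Its homology $\mbp_{**}(-)=\bp_*\otimes_{\Laz}\mgl_{**}(-)$ takes values in $\bp_*\bp$-comodules, and
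$$\mbp_{**}(\mbp\wedge-)=\bp_*\bp\otimes_{\bp_*}\mbp_{**}(-).$$
For $M\in\T$ we put $\omega(M)=\bigoplus_b\mbp_{2b,b}(M)$.

\begin{prop}\label{mbp}
The functor $\omega$ takes values in $\com(\Pa_*)$, and it takes cofibre sequences in $\T$ to short exact sequences. Moreover, $\omega(\X)=\F$ and $\omega(\X\wedge X_+)=\Ch^{iso}_*(X)$ for $X$ smooth and projective.
\end{prop}
\begin{proof}
Exactness follows from Lemma \ref{mgl}. The image of $I(p)$ generates the ideal $(p,v_1,v_2,\dots)$ of $\bp_*$, so $\omega(\X)=\F$. Every $\omega(M)$ is a module over $\omega(\X)$. It is therefore killed by this invariant ideal, and is a $\Pa_*$-comodule. We have $\F\otimes_{\Laz}\Omega_*(X)=\Ch_*(X)$ by \cite{LM}, so Lemma \ref{mgl} gives $\omega(\X\wedge X_+)=\Ch^{iso}_*(X)$. This group is finite by Theorem \ref{hom}. By the Thom isomorphism and exactness, all $\omega(M)$ are finite.
\end{proof}

The vanishing \eqref{pos} makes the Adams--Novikov spectral sequence converge without any completion.

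\begin{thm}\label{anss}
For $M\in\T$ and $s\ge0$ there is an isomorphism of finite groups
$$\pi_{2b-s,b}(M)\cong\Ext^{s,b}_{\Pa_*}(\F,\omega(M)).$$
For $s=0$ it is the Hurewicz map.
\end{thm}
\begin{proof}
Let $J$ be the cofibre of $\s_{(p)}\to\mbp$, and put $M_t=\Sigma^{-t}J^{\wedge t}\wedge M$. The Adams--Novikov tower consists of the cofibre sequences $M_{t+1}\to M_t\to\mbp\wedge M_t$. Since $J$ is a retract of $(\mgl/\s)_{(p)}$, we have
\begin{equation}\label{conv}
\pi_{2b-s,b}(M_t)=0\qquad\text{for } t>s.
\end{equation}
So the spectral sequence of the tower converges, with a finite filtration in each bidegree.

By Lemma \ref{mgl}, the homotopy of $\mbp\wedge M_t$ is concentrated in Chow--Novikov degree $-t$. There it equals $\overline{\Pa}_*^{\otimes t}\otimes\omega(M)$, where $\overline{\Pa}_*=\Pa_*/\F$. Thus the $E_1$-page is the reduced cobar complex of $\omega(M)$, and only filtration $s$ contributes to $\pi_{2b-s,b}(M)$. There are no higher differentials, for degree reasons. The cobar complex is finite in each bidegree by Proposition \ref{mbp}.
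\end{proof}

\section{The category of isotropic spectra}

We can now identify the categories. By \eqref{pos} and duality, mapping spaces in $\T$ are discrete. So $\T$ and $\T_{cell}$ are ordinary exact categories, whose short exact sequences are the cofibre sequences. The bounded derived $\infty$-category of an exact category is its stable hull \cite{Kl}. Hence the inclusions extend to exact functors from $\D^b(\T)$ and $\D^b(\T_{cell})$ to $\SH(k/k)$.

\begin{prop}\label{hull}
These functors induce equivalences
$$\Ind\D^b(\T)\simeq\SH(k/k),\qquad\Ind\D^b(\T_{cell})\simeq\SH(k/k)_{cell}.$$
\end{prop}
\begin{proof}
Let $\T'$ be $\T$ or $\T_{cell}$. Its objects are compact generators of the target. So it suffices to show that the map of $\delta$-functors
$$\Ext^s_{\T'}(M,M')\to[M,\Sigma^sM']$$
is bijective for $M,M'\in\T'$ and all $s$. This is clear for $s\le0$. For $s>0$, every Yoneda extension is killed by an admissible monomorphism $M'\to M''$. By the usual dimension shifting, it is enough to prove the same for the elements of $[M,\Sigma^sM']$.

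By Lemma \ref{mgl} and duality, $[M,\Sigma^sM'\wedge\mgl]=0$. Since $M$ is compact, every element of $[M,\Sigma^sM']$ is killed by $M'\to M'\wedge\mgl_n$ for some $n$. The cofibre of this map lies in $\T'$, so it is an admissible monomorphism.
\end{proof}

\begin{prop}\label{heart}
The functor $\omega:\T_{cell}\to\com(\Pa_*)$ is an equivalence of exact categories.
\end{prop}
\begin{proof}
Write $\F(b)=\omega(\X(b))$, and let $M'\in\T_{cell}$. By Theorem \ref{anss}, $\omega$ is bijective on maps $\X(b)\to M'$. Consider the homomorphism
$$[\X(b),\Sigma M']\to\Ext^1_{\Pa_*}(\F(b),\omega(M'))$$
induced by $\omega$ on extensions. It is injective, because a splitting in comodules lifts to $\T_{cell}$. By Theorem \ref{anss}, its source and target are finite of the same order. So it is bijective.

Every object of $\T_{cell}$ is obtained from $0$ by successive extensions with quotients $\X(b)$. Induction on the source and the five lemma show that $\omega$ is fully faithful. A nonzero finite comodule has a quotient $\F(b)$, with $b$ its top weight. Induction on the dimension and the bijection above show that $\omega$ is essentially surjective.

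Finally, suppose that $M'\to M\to M''$ becomes short exact under $\omega$. The composite is zero, so the cofibre of $M'\to M$ maps to $M''$. Let $R$ be the cofibre of this last map. Then $\mbp\wedge R$ is cellular with trivial homotopy groups, so it vanishes. Hence $R\simeq\Sigma^{-t}J^{\wedge t}\wedge R$ for all $t$. As $R$ is built from finitely many shifts of objects of $\T$, \eqref{conv} gives $\pi_{**}(R)=0$. So $R=0$, and our sequence is a cofibre sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Combine Propositions \ref{hull} and \ref{heart}. The equivalence takes $\X(b)$ to $\F(b)$, which gives the statement on homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} for $\SH(k/k)$]
The equivalence is Proposition \ref{hull}. The formula follows from Proposition \ref{mbp} and Theorem \ref{anss}. By the same theorem, \eqref{pos} and duality, the groups $[M,\Sigma^sM']$ are finite for $M,M'\in\T$ and $s\in\Z$. Finiteness passes to the thick subcategory generated by $\T$, which consists of all compact objects.
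\end{proof}

\section{The category of isotropic motives}

It remains to treat $\DM(k/k)$, taken with $\F$-coefficients. By \cite{RO}, it is the category of modules over $\X\wedge\hz$. The following proposition completes the proof of Theorem \ref{B}. For $p=2$, its last part agrees additively with Vishik's computation over flexible fields \cite[Theorem 3.7]{V1}.

\begin{prop}
Hom-groups between compact objects of $\DM(k/k)$ are finite. As a bigraded vector space, $\pi_{**}(\X\wedge\hz)$ is an exterior algebra on classes $r_j$ of bidegree $(2p^j-1,p^j-1)$, for $j\ge0$.
\end{prop}
\begin{proof}
Choose polynomial generators $x_i$ of $\Laz$, of dimension $i$, with $x_{p^j-1}\in I(p)$. The Hopkins--Morel theorem \cite[Theorem 7.12]{H} gives $\hz\simeq\mgl/(p,x_1,x_2,\dots)$.

Let $X$ be smooth and projective. By Lemma \ref{mgl}, $\mgl_{**}(\X\wedge X_+)$ is an $\Laz/p$-module concentrated in nonnegative weights. Its module of indecomposables is the finite group $\Ch^{iso}_*(X)$. So it is finite in each bidegree. Coning off $p,x_1,x_2,\dots$ in turn preserves this finiteness and the vanishing in negative weights, and the $x_i$ with $i>b$ do not affect weight $b$. Hence each $\pi_{a,b}(\X\wedge\hz\wedge X_+)$ is finite. Twists of motives of smooth projective varieties generate the compact objects and are closed under duals and tensor products. The first claim follows.

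For $X=\Spec k$ we start from $\Laz/I(p)=\F[x_i:i\ne p^j-1]$. Coning off these polynomial generators leaves $\F$. The remaining elements, $p$ and the $x_{p^j-1}$, vanish in $\pi_{**}(\X\wedge\mgl)$. Coning off each of them therefore replaces a module $M$ by $M\oplus\Sigma^{2p^j-1,p^j-1}M$, where $j=0$ corresponds to $p$.
\end{proof}

\begin{rem}
Anisotropic cycles are numerically trivial mod $p$. So Theorem \ref{hom} identifies $\Ch^{iso}_*(X)$ with the numerical Chow group mod $p$ whenever homological and numerical equivalence mod $p$ agree on $X$. Over flexible fields of characteristic zero this identification holds for every $X$ \cite{V2}. Our method does not give that over function fields, because the hypothesis $y\cdot c_r(E)=0$ of Theorem \ref{lef} is cohomological. The question remains open.
\end{rem}

\end{document}
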